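# Graph Connectivity Below the log log n Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute connected components in $O(\log d+\sqrt{\log\log n})$ rounds of massively parallel computation, with $n^\delta$ words per machine and linear total memory. Here $d$ is the largest diameter of a component. The best previous bound, from 2019, was $O(\log d+\log\log n)$. We also give a CRCW PRAM algorithm with $O(\log d+\log\log n)$ time and linear work. This replaces the spectral gap by the diameter in a theorem of Farhadi, Liu and Shi.

## 1. Previous work and new results

The input is a simple undirected graph with $n$ vertices and $m$ edges, whose components have diameter at most $d$. Put $N=m+2n$. Logarithms are base 2 and are taken to be at least 1 in asymptotic bounds. "Whp" means with probability $1-n^{-c}$ for any fixed $c$.

### Massively parallel computation

In low-space MPC, each machine stores, sends and receives $O(n^\delta)$ words per round, for a fixed $\delta\in(0,1)$. The following bounds are known with $O(N)$ total memory.

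- Label propagation takes $O(d)$ rounds.
- Andoni, Song, Stein, Wang and Zhong [1] obtained $O(\log d\cdot\log\log_{N/n}n)$ rounds.
- Behnezhad, Dhulipala, Esfandiari, Łącki and Mirrokni [2] obtained $O(\log d+\log\log_{N/n}n)$ rounds. This was derandomized in [3, 4], and was still cited as the best known bound in October 2026 [5].
- The 1-vs-2-cycles conjecture implies an $\Omega(\log d)$ lower bound [2, 3].

Balliu, Latypov, Maus, Olivetti and Uitto [6] describe the removal of the additive $\log\log n$ as a major open question, and remove it for forests. We show that $\log\log n$ rounds are not necessary on general graphs.

**Theorem 1.** For every fixed $\delta\in(0,1)$, a randomized MPC algorithm with $O(n^\delta)$ words per machine and $O(m+n)$ total memory computes the connected components whp in
$$O\Big(\log d+\sqrt{\log\log_{N/n}n}\Big)$$
rounds. It need not know $d$.

This is $o(\log\log n)$ whenever $d=(\log n)^{o(1)}$, which is the whole range that the conditional lower bound allows. It is conditionally optimal for all $d\ge 2^{\sqrt{\log\log n}}$. On sparse graphs the previous bound was optimal only for $d\ge(\log n)^{\Omega(1)}$.

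### PRAM

Liu, Tarjan and Zhong [7] achieved $O(\log d+\log\log_{N/n}n)$ time on the ARBITRARY CRCW PRAM, with superlinear work. Farhadi, Liu and Shi [8] achieved linear work in time $O(\log(1/\lambda)+\log\log n)$, where $\lambda$ is the least spectral gap of a component. They point out an obstacle to a bound in terms of $d$: edge sampling can greatly increase the diameter.

**Theorem 2.** On the ARBITRARY CRCW PRAM, connected components can be computed whp in $O(\log d+\log\log n)$ time and $O(m+n)$ work.

Since $d=O((\log n)/\lambda)$, this implies the bound of [8]. On two expanders joined by an edge, it improves that bound from $O(\log n)$ to $O(\log\log n)$.

We do not settle whether $O(\log d)$ rounds suffice for every $d$, or whether the time bound of Theorem 1 holds on a PRAM.

### The idea

In [2], every vertex has a memory budget. In each round it either shortcuts its neighbourhood or raises its budget to a constant power. The term $\log\log n$ counts the raises. We make one raise worth $R$ of the old ones, after $O(R+\log d)$ rounds of preparation.

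The preparation handles all budgets in parallel, on sparse random samples of the graph (Section 5). These samples may be disconnected or have huge diameter. Even so, the existence of a shallow spanning tree forces them to be useful (Section 6). In any graph that arises later, an edge either leads to a much larger budget or can be routed through one of a few hubs. Hubs let us shorten paths in linear memory even when degrees are high. The total is $O(\log d+R+(\log\log n)/R)$ rounds.

The process in Section 3 is a variant of the algorithm of [2]. Section 5 uses ball growing [9], random orders [10], and the dyadic chaining from the Birkhoff–Kakutani metrization theorem. Section 8 combines the sampling argument of [11] with the greedy spanner [12].

## 2. Conventions

**Primitives.** Sorting and prefix sums take $O(1)$ MPC rounds and linear memory [13]. Hence so do removing duplicates, aggregating over neighbourhoods, sampling random neighbours and joining tables. Memory is linear in the size of the input plus the output.

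**Projections.** To *project* a graph by a map $\psi$, replace every edge $uv$ by $\psi(u)\psi(v)$, and drop loops and duplicates. Projection does not increase distances. We delete consecutive repetitions from walks without comment.

**Safety.** Every edge, map value and list entry that we create relates two vertices of the same input component. We call such objects *safe*. Safety will be evident from the constructions, and holds for all random choices.

**Guessing the diameter.** Let $R_0$ be a large constant. Fix an integer
$$R\ge R_0+\sqrt{\log\log_{N/n}n},\qquad\text{and put } D=2^R .$$
We describe an attempt that takes $O(R)$ rounds and succeeds whp if $d\le D$.

We compute the size of each object before generating it, and abort if a stated bound would be exceeded. By safety, an output labelling is correct exactly when the ends of every edge have equal labels, which we check. Doubling $R$ after each failure then proves Theorem 1. In Sections 4–7 we assume $d\le D$.

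**Packed trials.** Twice we need a random choice of one bit per vertex that succeeds with constant probability. We run $O(\log n)$ trials at once, packing the bits of a vertex into $O(1)$ words. Each vertex learns its outcome in every trial from a bitwise OR over neighbours. The machines sum polylogarithmically many counters and keep the best trial. This succeeds whp, in $O(1)$ rounds and linear memory.

## 3. The doubling process

The process has parameters $S,b,I,T$, where $b$ exceeds a large constant and $T\le b^{1/4}$. Its input is a graph with at most $S$ edges and at most $S/b^4$ vertices. Put $b_i=b^{(9/8)^i}$.

Each vertex has a *height* in $\{0,\dots,I\}$, initially 0. At the start of a round, a vertex of height $i<I$ is *crowded* if it has more than $b_i$ neighbours of height $i$. Each of the $T$ rounds has three steps.

1. Every uncrowded vertex of height $i<I$ makes its neighbours of height $i$ into a clique.
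2. For each $i<I$, choose *leaders* of height $i$ so that every crowded vertex of height $i$ is one of them or is adjacent to one. Then raise the height of every leader by one.
3. Map every vertex to a highest vertex of its closed neighbourhood, and project.

To choose leaders, pick each vertex of height $i$ with probability $b_i^{-0.9}$. Add each crowded vertex that has no picked neighbour of its height. The expected fraction of leaders is at most $b_i^{-0.9}+\exp(-b_i^{0.1})\le2b_i^{-0.9}$. With packed trials, the fraction is at most $4b_i^{-0.9}$ whp.

Let $n_i$ be the number of vertices that ever have height $i$. Then $n_{i+1}\le4Tb_i^{-0.9}n_i\le n_i/\sqrt{b_i}$, and so
$$n_i\le S/b_i^4. \tag{1}$$
At most $T\sum_i n_ib_i^2\le S$ edges are ever added. The process therefore takes $O(T)$ MPC rounds and $O(S)$ memory.

Let $g_t$ be the composition of the first $t$ projections, and let $h_t(x)$ be the height of $g_t(x)$ after round $t$. Write $x\sim_t y$ if either of the following holds after round $t$:

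- $g_t(x)$ and $g_t(y)$ are equal or adjacent (the *genuine* case);
- $h_t(x)=h_t(y)=I$.

Three properties follow directly from the steps.

- **(P1)** The heights $h_t(x)$ never decrease, and $x\sim_t y$ implies $x\sim_{t+1}y$.
- **(P2)** If $x\sim_t y$, then $h_{t+1}(x)\ge h_t(y)$.
- **(P3)** If $x\sim_t y\sim_t z$ and $h_t(x)=h_t(y)=h_t(z)$, then $x\sim_{t+1}z$ or $h_{t+1}(y)>h_t(y)$.

For (P3), height $I$ is trivial. At lower heights, use Step 1 if $g_t(y)$ is uncrowded, and Steps 2 and 3 if it is crowded.

Define $x\approx_s y$ to mean that some $t\le T$ satisfies
$$x\sim_t y\quad\text{and}\quad t\le3\big(s+\max\{h_t(x),h_t(y)\}\big).$$
These relations are reflexive and symmetric, and $\approx_0$ contains every input edge.

**Lemma 3.** If $3(s+1+I)\le T$ and $x\approx_s y\approx_s z$, then $x\approx_{s+1}z$.

*Proof.* Let $\bar h_t=\max\{h_t(x),h_t(y),h_t(z)\}$. Consider the times $t$ with $x\sim_t y\sim_t z$ and $t\le3(s+\bar h_t)$. By (P1), the later of the two witnessing times is one of them. Take the largest such $t$, and put $i=\bar h_t$. Note that $t+3\le T$.

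By maximality, $\bar h_{t+3}=i$. Applying (P2) twice shows that all three heights equal $i$ at time $t+2$. Now (P3) gives $x\sim_{t+3}z$. Finally, $t+3\le3(s+1+i)$. ∎

By induction, whenever $3(s+I)\le T$,
$$\operatorname{dist}(x,y)\le2^s\ \Longrightarrow\ x\approx_s y\ \Longrightarrow\ x\sim_{3(s+I)}y. \tag{2}$$

## 4. Preprocessing

Put $b=\max\{D,(N/n)^{1/4}\}$. First reduce the number of non-isolated vertices to at most $N/b^4$ by $O(R)$ standard random-mate steps. In such a step every vertex flips a coin, and every tails vertex with a heads neighbour is projected onto one. Each non-isolated vertex disappears with probability at least $1/4$. With packed trials, at least an eighth of them disappear whp.

Next run the doubling process with $S=N$, $T=3(R+I)$, and a value $I=O(R)$ chosen below. The condition $T\le b^{1/4}$ holds because $R_0$ is large.

By (2), each resulting vertex of height below $I$ is adjacent to all other vertices of its component. Project once more, sending each vertex to the maximum of its closed neighbourhood in the order (height, name). Every component is now a single vertex or consists of vertices of height $I$. Discard the isolated vertices, whose components are finished. By (1), at most $N/b_I^4$ vertices remain.

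If $D>\log n$, choose $I=O(\log\log n)=O(R)$ with $b_I^4>N$. Nothing remains, and the attempt is complete.

From now on assume $D\le\log n$. In particular, $n$ is large. Define
$$\beta_0=\max\{\log^{100}n,\ N/n\},\qquad \beta_j=\beta_0^{2^j},\qquad K_j=\beta_j^{D^2}.$$
Thus $K_{j+1}=K_j^2$. Choose the least $I$ with $b_I^4\ge K_0^{40}$. Then
$$I=O\big(R+\log(\log\beta_0/\log b)\big)=O(R).$$
Indeed, if $N/n\ge\log n$, the ratio $\log\beta_0/\log b$ is bounded. Otherwise its logarithm is $O(\log\log\log n)$, while $R=\Omega(\sqrt{\log\log n})$.

We are left with a graph $G=(V,E)$ whose components have diameter at most $D$, and
$$|V|\le N/K_0^{40},\qquad |E|\le2N.$$
Assume $V\neq\emptyset$, and let $J$ be the largest $j$ with $K_j^{39}\le N$. Then
$$J\le\log\log_{N/n}n\le R^2. \tag{3}$$

The graph $G$ stays fixed through Section 7. For the analysis only, fix a rooted breadth-first spanning forest of $G$. It has depth at most $D$. Every vertex counts as its own ancestor.

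## 5. Precomputed tables

Let $\infty$ be a new symbol. Each stored occurrence of $\infty$ carries a vertex called its *witness*. Witnesses are ignored when symbols are compared.

**Lemma 4.** Let $0\le j\le J$, and let $G'$ contain each edge of $G$ independently with probability $1/\beta_j$. In $O(R)$ rounds and $O(N/\log^3n)$ memory, we can compute a set $W\subseteq V$ and lists $\Lambda(x)\subseteq V\cup\{\infty\}$ for $x\in V$, such that whp:

1. $|W|\le N/K_{j+R}^{41}$, and $|\Lambda(x)|\le K_j$ for all $x$.
2. All list entries and witnesses are safe, and all witnesses lie in $W$.
3. There is a function $c:V\to V\cup\{\infty\}$ with $c(y)\in\Lambda(x)$ whenever $\operatorname{dist}_{G'}(x,y)\le D$.

We call the output a *$j$-table*. The function $c$ is used only in the analysis.

*Proof.* Write $\beta=\beta_j$. For an isolated vertex $y$ of $G'$, set $\Lambda(y)=\{y\}$ and $c(y)=y$. Whp $G'$ has at most $3N/\beta$ edges, so its set $U$ of non-isolated vertices has size at most $6N/\beta$. Put
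$$S=6N/\sqrt\beta,\qquad b=\beta^{1/8},\qquad M=672D^3,\qquad Z=b^{M/2}=K_{j+R}^{42}.$$
Take the least $I$ with $b_I\ge Z$, and let $T=3(4R+10+I)$. Both are $O(R)$, and $T\le b^{1/4}$. Run the doubling process on $G'[U]$, storing all intermediate graphs and maps.

*Nested balls.* For $0\le i\le M+1$, write $i=2^{a_1}+\dots+2^{a_r}$ with $a_1<\dots<a_r\le 3R+10$. Let $B_i(x)$ be the set of ends $x_r$ of chains
$$x\approx_{R+a_1}x_1\approx_{R+a_2}\cdots\approx_{R+a_r}x_r .$$
In particular, $B_0(x)=\{x\}$. For $i\le M$,
$$x\approx_R y\ \Longrightarrow\ B_i(y)\subseteq B_{i+1}(x). \tag{4}$$
To see this, prepend the link $x\approx_R y$ to a chain from $y$. While the first two links have the same index, merge them by Lemma 3. This is exactly the carrying in the binary addition $i+1$. Taking $x=y$ also gives $B_i(x)\subseteq B_{i+1}(x)$.

*The set $W$.* Draw $O(\log n)$ random subsets of $U$, each with density $(\log^2n)/Z$, and let $X_0$ be the smallest. Whp $|X_0|\le N/Z$, by Markov's inequality applied to each draw. Also whp, every drawn set meets every $B_M(y)$ of size greater than $Z$.

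Let $W$ consist of $X_0$ and the vertices of height $I$. By (1), $|W|\le2N/Z$. Put
$$X=X_0\cup\{x:h_T(x)=I\}.$$
Every $x\in X$ supplies a witness in $W$, namely $x$ or $g_T(x)$.

*The lists.* Draw $\lceil b\log^2n\rceil$ independent random orders of $U$. For each $x\in U$ and each $i\le M+1$:

- If $B_i(x)$ meets $X$, put $\infty$ in $\Lambda(x)$.
- Otherwise, put in $\Lambda(x)$ the first element of $B_i(x)$ under each order.

Each list has size $O(Mb\log^2n)$, which is at most $K_j$.

*The function $c$.* Fix $y\in U$. By (2), every $x$ within distance $D$ of $y$ in $G'$ satisfies $x\approx_R y$. If $B_M(y)$ meets $X$, set $c(y)=\infty$. By (4), $B_{M+1}(x)$ meets $X$ for all these $x$, as required.

Otherwise $|B_M(y)|\le b^{M/2}$. So some even $i\le M-2$ has $|B_{i+2}(y)|\le b|B_i(y)|$. Whp, in one of the orders, the first element of $B_{i+2}(y)$ lies in $B_i(y)$. Let $c(y)$ be that element. For every $x\approx_R y$, (4) gives
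$$B_i(y)\subseteq B_{i+1}(x)\subseteq B_{i+2}(y)\subseteq B_M(y).$$
Thus $B_{i+1}(x)$ avoids $X$, and its first element in that order is $c(y)$. Hence $c(y)\in\Lambda(x)$.

*Computation.* It suffices to follow links that have a genuine witnessing time. Any other link has both ends in $X$. A chain that visits $X$ can be stopped at its first visit and completed by reflexive links. So genuine links detect whether $B_i(x)$ meets $X$, and in that case find a safe witness. In the other case they generate all of $B_i(x)$.

A minimum over genuine $\approx_s$-neighbours takes $O(1)$ rounds and $O(ST)$ memory. For all $t$ in parallel, take minima over the fibres of $g_t$. Pass them across the edges and implicit loops at time $t$ that satisfy the height condition. Then return them to the fibres.

A minimum over $B_i(x)$ is a composition of $O(R)$ such operations. Run all indices $i$ and all orders in parallel, together with one order that puts $X$ first. The memory is
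$$O(STMb\log^2n)=O(N\beta^{-3/8}\log^6n)=O(N/\log^3n).\qquad∎$$

The algorithm will use $O(R\log n)$ independent $j$-tables for each $j\le J$, fewer than $\log^3n$ in total. **We build them all at the start, in parallel**, in $O(R)$ rounds and $O(N)$ memory. Each table is used once, so it is independent of the graph to which it is applied.

## 6. Finding hubs

Given the sample $G'$ of a table, say that $x$ *reaches* $y$ if $y$ is an ancestor of $x$ and the whole tree path between them lies in $G'$. In that case $c(y)\in\Lambda(x)$.

The next lemma is where we use the small diameter of $G$. Its bound does not depend on any degrees.

**Lemma 5.** Let $G'$ be the sample of a $j$-table. Draw $x_0,\dots,x_r$ independently from one distribution on a component of $G$, independently of $G'$. The probability that none of $x_1,\dots,x_r$ reaches an ancestor of $x_0$ is at most $K_j/(r+1)$.

*Proof.* First fix $x_0,\dots,x_r$. Put $q=\beta_j^{-D}$. A vertex reaches any given ancestor with probability at least $q$.

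Call an index $i$ *lonely at $y$* if $x_i$ lies in the subtree of $y$, and no $x_{i'}$ with $i'\ne i$ reaches an ancestor of $x_i$ within that subtree. Let $f(y)$ be the expected number of such indices. We show by induction that $f(y)\le q^{-h}$ when the subtree of $y$ has depth at most $h$.

If some $x_i$ equals $y$, no other index is lonely at $y$, so $f(y)\le1$. Otherwise let $y_1,\dots,y_s$ be the children of $y$ whose subtrees contain some $x_i$. If $s=0$, then $f(y)=0$.

An index below $y_a$ is lonely at $y$ only if it is lonely at $y_a$ and no $x_i$ in the other $s-1$ subtrees reaches $y$. These two events depend on disjoint sets of edges. The second has probability at most $(1-q)^{s-1}$. Since $sq(1-q)^{s-1}\le1$,
$$f(y)\le s(1-q)^{s-1}\max_a f(y_a)\le q^{-1}\max_a f(y_a).$$

So the expected number of indices lonely at the root is at most $q^{-D}=K_j$. For random $x_0,\dots,x_r$, all indices are equally likely to be lonely. ∎

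We now replace almost every edge of an arbitrary safe graph by a connection through a hub. Each vertex chooses a single label, so testing an edge needs only constant memory.

**Lemma 6.** Let $K=K_j$ with $j\le J$. Let $\Gamma$ be a safe graph on $V$ with at most $N/K^{30}$ non-isolated vertices. Using $O(\log n)$ fresh $j$-tables, we can give each non-isolated vertex $v$ a label $a(v)\in V\cup\{\infty\}$ and a list $L(v)$ of size at most $K^{13}$, with the following guarantee. Whp, all but a $1/K$ fraction of the edges $uv$ satisfy
$$a(u)\in L(v)\quad\text{and}\quad a(v)\in L(u). \tag{5}$$
Computing these objects and testing (5) on every edge takes $O(1)$ rounds and $O(|E(\Gamma)|+N/K)$ memory, apart from the tables.

*Proof.* For each table, do the following independently. Every non-isolated vertex $v$ draws three sequences $\sigma_1(v),\sigma_2(v),\sigma_3(v)$ of independent uniform neighbours in $\Gamma$. Their lengths are $K^3$, $K^2$ and $K^6$. (We ignore rounding.) Compute
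$$L_0(v)=\Lambda(v),\qquad L_i(v)=\bigcup_{x\in\sigma_i(v)}L_{i-1}(x)\quad(i=1,2,3).$$
Then $|L_3(v)|\le K^{12}$.

Let $L(v)$ be the union of the lists $L_3(v)$ over all the tables. Finally, each $u$ draws $K^5$ further uniform neighbours $v$. It takes as $a(u)$ a symbol that occurs in the largest number of their lists $L(v)$.

This uses $O(K^{18})$ words per non-isolated vertex. Condition (5) is tested by sorting the queries $(v,a(u))$ together with the list entries. This gives the resource bounds.

For the guarantee, consider one table. Let $Y_0(v)$ be the set of vertices that $v$ reaches, and put
$$Y_i(v)=\bigcup_{x\in\sigma_i(v)}Y_{i-1}(x).$$
By Lemma 4, $c(Y_i(v))\subseteq L_i(v)$. Define, when they exist:

- $y(u,v)$, the highest ancestor of $u$ in $Y_1(v)$;
- $y(u)$, the highest ancestor of $u$ in $Y_2(u)$;
- $Q(v)$, the set of all ancestors of vertices in $\sigma_1(v)$.

Note that $|Q(v)|\le(D+1)K^3\le K^4$.

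Let $(u,v)$ be a uniformly random ordered pair of adjacent vertices. Given either end, the other is a uniform neighbour of it. We bound three bad events.

1. *$y(u,v)$ does not exist.* Given $v$, the vertex $u$ and the entries of $\sigma_1(v)$ are independent and identically distributed. By safety they lie in one component of $G$. Lemma 5 bounds the probability by $K^{-2}$.

2. *$y(u,v)$ exists, and $y(u)$ is missing or strictly lower.* Condition on $G'$, on all sequences $\sigma_1$, and on $u$. The event says that $v$ supplies a strictly higher ancestor of $u$ than every entry of $\sigma_2(u)$ does. By symmetry its probability is at most $K^{-2}$.

3. *$y(u)\in Q(v)$, but no entry $u'$ of $\sigma_3(v)$ has $y(u')=y(u)$.* Condition on $G'$, on all sequences $\sigma_1,\sigma_2$, and on $v$. Put $\pi_z=\Pr[y(u)=z]$. The probability is
$$\sum_{z\in Q(v)}\pi_z(1-\pi_z)^{K^6}\le|Q(v)|/K^6\le K^{-2}.$$

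Suppose none of these occurs. Then $y(u)$ is an ancestor of $y(u,v)$, so it lies in $Q(v)$. Hence it equals $y(u')$ for some $u'\in\sigma_3(v)$, and therefore $y(u)\in Y_3(v)$.

By Markov's inequality, with probability at least $1/2$ we have $y(u)\in Y_3(v)$ for all but a $6/K^2$ fraction of the ordered pairs. Whp this happens for one of the tables. For that table, the symbol $c(y(u))$ depends only on $u$, and it lies in $L(v)$ for all those pairs.

Let $f_u(z)$ be the fraction of neighbours $v$ of $u$ with $z\in L(v)$. We have shown that the degree-weighted average of $\max_z f_u(z)$ is at least $1-6/K^2$. By Hoeffding's inequality, the final $K^5$ samples estimate every $f_u(z)$ within $K^{-2}$ whp. So $f_u(a(u))\ge\max_z f_u(z)-2/K^2$.

Thus at most an $8/K^2$ fraction of ordered pairs fail, and at most a $16/K^2\le1/K$ fraction of edges fail. ∎

To treat all budgets at once, we give each vertex of $V$ a nonnegative integer *level*. Levels are unrelated to the heights of Section 3, and they only increase. They have *load $\mu$* if, for every $j\ge0$, at most $\mu N/K_j^{40}$ vertices have level at least $j$.

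Initially all levels are 0, and the load is 1. While the load is at most $K_0$, no level exceeds $J$.

**Lemma 7.** Let $\Gamma$ be a safe graph on $V$ with at most $3N$ edges. Suppose the levels have load $\mu$, where $1\le\mu\le K_0/2000$. In $O(1)$ rounds and $O(N)$ memory, using $O(\log n)$ fresh $j$-tables for each $j$, we can raise some levels and compute safe sets $A(v),H(v)\subseteq V$ containing $v$, such that whp:

**(a)** Let $(u,v)$ be an ordered adjacent pair whose ends both had level at least $j$. Then $A(u)$ contains one of the following:

- a *jump*: a vertex of new level at least $j+R$;
- a *hub*: a vertex of $H(v)$ of new level at least $j$.

**(b)** $\sum_v\big(|A(v)|+|H(v)|^2\big)\le N/K_0$.

**(c)** $\sum_v\deg_\Gamma(v)\,|A(v)|\le|E(\Gamma)|\log n+N/K_0$.

**(d)** The new levels have load $2000\mu$.

*Proof.* For every $j$, raise each vertex of degree at least $K_j^{40}$ to level at least $j$. Call the resulting levels $\ell$. They have load $\mu+6\le7\mu$, and a vertex with $\ell(v)=j$ has degree less than $K_j^{80}$. It suffices to prove (a) with respect to $\ell$.

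Start with $A(v)=H(v)=\{v\}$. Let $E_j$ consist of the edges $uv$ with $\min\{\ell(u),\ell(v)\}=j$. These edges touch at most $7\mu N/K_j^{40}\le N/K_j^{39}$ vertices.

For all $j$ in parallel, apply Lemma 6 to $E_j$ ninety times, each time deleting the edges that satisfy (5). After each application, do the following for each participating vertex $v$.

- Add $L(v)\setminus\{\infty\}$ to $H(v)$.
- If $a(v)\ne\infty$, add $a(v)$ to $A(v)$ and raise it to level at least $j$.
- If $a(v)=\infty$, add its witness to $A(v)$ and raise the witness to level at least $j+R$.

Every deleted edge now satisfies (a) in both directions.

At most $3N/K_j^{90}$ edges of $E_j$ are left. For each such edge $xy$, named so that $\ell(x)=j$, add $y$ to both $A(x)$ and $H(x)$. Then $y$ is a hub for both $(x,y)$ and $(y,x)$. This proves (a).

Let $e(x)$ count the leftover edges assigned to $x$ in this way. Then
$$\sum_x e(x)^2\le\sum_x e(x)\deg_\Gamma(x)\le\sum_j3N/K_j^{10}.$$
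A vertex with $\ell(v)=j$ has
$$|A(v)|\le91(j+1)+e(v),\qquad |H(v)|\le K_j^{14}+e(v).$$
There are at most $N/K_j^{39}$ such vertices, and $J\le\log\log n$. Summing gives (b) and (c).

For (d), count the vertices of new level at least $i$, in units of $N/K_i^{40}$.

- Vertices with $\ell(v)\ge i$ contribute at most $7\mu$.
- Labels from the sets $E_j$ with $j\ge i$ contribute at most $2\cdot90\cdot7\mu$.
- Witnesses number at most $\sum_{j:\,j+R\ge i}O(\log n)\,N/K_{j+R}^{41}$, so they contribute at most 1.

The total is less than $2000\mu$. ∎

## 7. Proof of Theorem 1

Let $k=2^{15}$. Start with $\Gamma=G$ and run $18R$ *epochs*, each as follows.

1. Apply Lemma 7 to $\Gamma$. Put
$$F_1=\{vz: v\in V,\ z\in A(v)\cup H(v)\}.$$
2. For $i=1,\dots,8$, apply Lemma 7 to $F_i$. With the new sets $A$ and $H$, put
$$F_{i+1}=\{vz: uv\in F_i,\ z\in A(u)\}\ \cup\ \{zz': z,z'\in H(v)\text{ for some }v\}.$$
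Here $uv$ ranges over both orientations. Since $u\in A(u)$, we have $F_i\subseteq F_{i+1}$.
3. Let $\Gamma^+=\Gamma\cup F_9$. Let $\phi(v)$ be a vertex of maximum level within distance $4k$ of $v$ in $\Gamma^+$. Replace $\Gamma$ by the projection of $\Gamma^+$ under $\phi$.

**Resources.** An epoch takes $O(1)$ rounds, since $\phi$ is found by $4k$ steps of propagating maxima. By Lemma 7(b) and (c),
$$|F_1|\le N/K_0,\qquad |F_{i+1}|\le|F_i|\log n+2N/K_0 .$$
These bounds also hold before duplicates are removed. Hence $|F_9|\le N/\log n$. Since $R\le\log\log n$, the graph $\Gamma$ always has at most $3N$ edges.

Lemma 7 is applied $162R$ times, so the precomputed tables suffice. The load stays at most $2000^{162R}=D^{O(1)}$. This is less than $K_0/2000$, because $K_0\ge2^{D^2}$ and $R_0$ is large.

**Lemma 8.** At the start of an epoch, let $P$ be a walk in $\Gamma$ from $x$ to $y$ with at most $k$ edges. Let $j$ and $j'$ be the least and greatest levels on $P$. After the epoch, there is a walk from $\phi(x)$ to $\phi(y)$ that has either

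(i) at most $k$ edges and all levels at least $j+R$, or

(ii) at most $k/4$ edges and all levels at least $j'$.

*Proof.* For $i=1,\dots,9$, we try to build a walk $P_i$ from $x$ to $y$ in $F_i$, with at most $3^{i-1}4^{9-i}$ edges and all levels at least $j$.

For $P_1$, replace each edge $uv$ of $P$ by $u,z,v$, where $z$ is a hub for $(u,v)$. This gives at most $2k=4^8$ edges.

Given $P_i$, cut it into pieces of four edges and possibly one shorter piece. Replace each full piece $v_0,v_1,v_2,v_3,v_4$ by $v_0,z,z',v_4$, where
$$z\in A(v_1)\cap H(v_2),\qquad z'\in A(v_3)\cap H(v_2)$$
are hubs for $(v_1,v_2)$ and $(v_3,v_2)$. The result is a walk $P_{i+1}$ in $F_{i+1}$ with at most $3\lceil|P_i|/4\rceil$ edges.

Suppose a required hub is missing. Then Lemma 7(a) supplies a jump. This is a vertex of level at least $j+R$ that is equal or adjacent in $\Gamma^+$ to a vertex of $P$ or of some $P_i$. It lies within distance $2k+1$ of $x$, and so within $4k$ of every vertex of $P$. Thus $\phi(P)$ satisfies (i).

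Otherwise $P_9$ exists and has at most $3^8\le k/4$ edges. Each of its vertices is within distance $2k$ of a vertex of $P$ of level at least $j'$. Thus $\phi(P_9)$ satisfies (ii). ∎

**Progress.** Give an edge whose lower end has level $i$ the weight
$$w(i)=(2k)^{(J-i)/R}\ge1.$$
Fix two vertices in one component of $G$, and follow their images under the successive maps $\phi$. By (3), they are initially joined by a walk of weight at most $D(2k)^{J/R}\le2^{17R}$.

Suppose their images are at distance at least $k/2$ at the start of an epoch. Cut a lightest walk between them into pieces of between $k/2$ and $k$ edges. A piece with least level $j$ and greatest level $j'$ has weight at least
$$\max\{w(j),\ (k/2)\,w(j')\}.$$
Lemma 8 replaces it by a walk of weight at most $k\,w(j+R)=w(j)/2$ in case (i), and at most $(k/4)\,w(j')$ in case (ii). So the least weight of a walk between the images at least halves.

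This cannot happen in all $18R$ epochs, unless the images coincide at the end. So their distance drops below $k/2$. It never increases afterwards.

**Output.** Let $\Phi$ be the composition of all the maps $\phi$. Give each $z\in\Phi(V)$ the value $\min\Phi^{-1}(z)$, and propagate minima in the final graph for $k/2$ steps. By safety, $\Phi(x)$ now holds the least vertex of the component of $x$ in $G$. Pull these labels back through the preprocessing maps.

The attempt takes $O(R)$ rounds and $O(N)$ memory, and succeeds whp. With the guessing scheme of Section 2, this proves Theorem 1. ∎

## 8. Proof of Theorem 2

We use two published tools for the ARBITRARY CRCW PRAM. Both succeed whp.

- **Vertex reduction** [8, Sections 4 and 8]. In $O(\log\log n)$ time and $O(m+n)$ work, a graph can be contracted within its components to at most $n/\log^{1000}n$ non-isolated vertices.
- **Compaction and hashing** [14, 15]. In $O(\log^*n)$ time and linear work, the $r$ marked items of an array can be moved to an array of length $O(r)$. Within the same bounds, one can build a static dictionary with constant-time lookups.

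### The doubling process on a PRAM

Take $b=\log^{100}n$, $T=O(\log n)$, and $I=O(\log\log n)$ with $b_I^4>N\ge S$. By (1), no vertex reaches height $I$, so all relations $\sim_t$ are genuine. We implement one round whp in $O(1)$ time and $O(S\log^2n)$ work, without removing duplicate edges.

*Leaders.* If $S/b_i^4<b_i$, no vertex of height $i$ is crowded, and we pick no leaders at that height. Otherwise pick each vertex of height $i$ with probability $b_i^{-0.9}$. By Chernoff bounds, whp every crowded vertex has a picked neighbour of its height, and at most $4S/b_i^{4.9}$ vertices are picked. This suffices for (1).

*Allocation.* For height $i$, reserve $2S\log^2n/b_i^4$ fresh blocks, each with $b_i^{2.5}$ cells and processors. Each vertex of height $i$ writes its name into $\log^2n$ random blocks. Whp it chooses a block that no other vertex chooses, so it wins at least one. Over all rounds, the blocks have total size at most $S$.

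*Cliques.* The block of $v$ holds $\log^2n$ hash tables of size $2b_i$. Each vertex draws one independent random position per table index. Each neighbour of $v$ of height $i$ is written into the tables of $v$ at its positions. If $v$ is uncrowded, whp each such neighbour is alone in some cell. The processors of the block store all pairs of table entries as new edges. Crowded vertices do the same. Their extra edges are safe and do not affect (P1)–(P3).

*Projection.* The vertices of each closed neighbourhood write their names into an array indexed by height. Its last nonempty cell is found in constant time with $(I+1)^2$ processors.

This also gives a connectivity algorithm for sparse graphs. By (2), every component is a clique after $O(\log d+I)$ rounds. One round later, the vertices of each clique have equal height. A crowded clique then rises in every round, and an uncrowded one stays uncrowded. So after $I$ more rounds, the tables of each vertex list all its neighbours.

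In every round, label each vertex by the largest name among itself and its table entries, using the pair processors. Stop when the ends of every edge have equal labels. For $S=N/\log^3n$, this takes $O(\log d+\log\log n)$ time and $O(N)$ work.

### Sparsifying without increasing the diameter

Apply vertex reduction and compaction. Call the resulting multigraph $G$. It has $n'\le n/\log^{1000}n$ vertices.

Sample its edges with probability $p=\log^{-7}n$ and compact the sample. Run the process on the sample with $S'=N/\log^6n$, for
$$T=3\big(\lceil\log(2\log n)\rceil+I\big)=O(\log\log n)$$
rounds. We obtain a map $g=g_T$ and a graph $G_T$ with at most $2S'$ edges. By (2), vertices within distance $2\log n$ in the sample have equal or adjacent images in $G_T$.

Store the edges of $G_T$ in a dictionary. In one pass over the edges $xy$ of $G$, *retain* $g(x)g(y)$ if it is neither a loop nor an edge of $G_T$.

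Few edges are retained. To see this, reveal the sample one edge of $G$ at a time, while growing an initially empty graph $C$. Call an edge *far* if its ends are at distance greater than $2\log n$ in the current $C$. Add it to $C$ if it is far and sampled. Every retained edge comes from a far edge.

The graph $C$ has no cycle of length at most $2\log n+1$. So it has no subgraph of minimum degree 3, and hence at most $2n'$ edges. Each far edge is added with probability $p$, whatever the history. By a Chernoff bound, whp there are only $O((n'+\log n)/p)$ far edges, which is at most $S'$.

The union of $G_T$ and the retained edges therefore has at most $3S'$ edges. It is a safe graph on $g(V(G))$, and it contains the entire projection of $G$. So its components correspond to those of $G$ and have diameter at most $d$.

Compact it, run the sparse algorithm above with $S=N/\log^3n$, and pull the labels back. The total is $O(\log d+\log\log n)$ time and $O(m+n)$ work whp. ∎
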